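\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\g}{\mathcal{G}}
\newcommand{\f}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\mB}{\mathfrak{B}}
\newcommand{\mE}{\mathfrak{E}}
\newcommand{\mF}{\mathfrak{F}}
\newcommand{\mS}{\mathfrak{S}}
\newcommand{\gs}{\sigma}
\newcommand{\gl}{\lambda}
\newcommand{\sm}{\setminus}
\newcommand{\kout}{\K(k\text{-out})}
\newcommand{\mn}{\medskip\noindent}

\begin{document}

\title{Shamir's Problem with linearly many edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $r\geq 3$ and let $n$ be a multiple of $r$. Kahn's solution of Shamir's Problem says that a random $r$-graph on $n$ vertices acquires a perfect matching when its last isolated vertex is covered, which takes about $(n/r)\log n$ edges. Devlin and Kahn conjectured something stronger: if each vertex chooses $k$ random edges containing it (the \emph{$k$-out} model), then a \emph{constant} $k$ is enough. We prove this and very nearly determine the constant.

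\mn
\textbf{Theorem 1.} \emph{There is an absolute constant $k_0$ such that the probability that the $k$-out $r$-graph has a perfect matching tends to $1$ if $k\geq k_0$ and $k\geq e^{r-1}/r+k^{-1/3}$, and tends to $0$ if $k<e^{r-1}/r$.}

\mn
The same holds for $r$-partite $r$-graphs. As a consequence we get an independent proof, and an extension, of Kahn's hitting time theorem.

\mn
\textbf{Theorem 2.} \emph{For some $c=c(r)>0$, with probability tending to $1$ the random $r$-graph process has edge-disjoint perfect matchings $M_j$, $j\leq c\log n$, with $M_j$ present as soon as the minimum degree reaches $j$.}
\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

An \emph{$r$-graph} on $V$ is a collection of $r$-subsets (\emph{edges}) of $V$, and a \emph{perfect matching} (p.m.) is a set of edges that partitions $V$. Throughout, $r\geq 3$ is fixed and $n=|V|$ is a large multiple of $r$.

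Shamir's Problem \cite{Erdos} asks how many random edges it takes to produce a p.m. To state the answer, list the $r$-subsets of $V$ in uniformly random order, let $\h_t$ consist of the first $t$ of them, and set
\[
T_j=\min\{t:\h_t\text{ has minimum degree at least }j\}.
\]
Then $T_1\sim (n/r)\log n$ w.h.p.\footnote{With probability tending to $1$ as $n\to\infty$.} Johansson, Kahn and Vu \cite{JKV} showed that $O(n\log n)$ edges suffice, a bound that now also follows from the general threshold theorems of \cite{FKNP,PP}. Kahn \cite{AsSh} improved this to $(1+\varepsilon)(n/r)\log n$, and in \cite{AsSh,HT} proved the hitting time version:

\begin{thm}[Kahn]\label{Kahn}
W.h.p.\ $\h_{T_1}$ has a perfect matching.
\end{thm}

\noindent
This has since been transferred to clique factors \cite{HKMP}, and its method has been adapted to loose Hamilton cycles \cite{FP,LL}.

These results concern hypergraphs whose average degree is at least of order $\log n$, and the argument of \cite{HT} needs logarithmic degrees. Yet the expected number of p.m.s is exponentially large once the average degree is a constant greater than $e^{r-1}$. Is the logarithm needed for anything besides covering the vertices?

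The standard way to make such a question precise is the \emph{$k$-out} model. Let the \emph{host} $\K$ be either the complete $r$-graph on $V$ or the complete $r$-partite $r$-graph with parts of size $n/r$. Each vertex independently chooses a uniform set of $k$ edges of $\K$ containing it, and $\kout$ consists of all chosen edges. For $r=2$, Walkup \cite{Walkup} and Frieze \cite{Frieze86} showed that $k=2$ gives a p.m.\ w.h.p. For larger $r$, Devlin and Kahn \cite[Section 1]{DK} proposed the following.

\begin{conj}\label{Conj}
For each $r$ and either host there is a $k$ such that $\kout$ has a perfect matching w.h.p.
\end{conj}

\noindent
They pointed out that this would imply the theorem of \cite{JKV} and that $k$ must be at least exponential in $r$, and they proved the analogue for \emph{fractional} matchings, with $k=r^{O(r)}$. The closest earlier result at bounded degree that we know of is that of Cooper, Frieze, Molloy and Reed \cite{CFMR}, who settled the question for random \emph{regular} $r$-graphs by the second moment method. In the $k$-out model the degrees fluctuate, and that method loses an exponential factor.

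We prove Conjecture~\ref{Conj} with an almost exact value of $k$.

\begin{thm}\label{ThmA}
There is an absolute constant $k_0$ such that the following holds for every $r\geq 3$, every fixed $k$ and either host.

\noindent{\rm (a)} If $k<e^{r-1}/r$, then w.h.p.\ $\kout$ has no perfect matching.

\noindent{\rm (b)} If $k\geq k_0$ and $k\geq e^{r-1}/r+k^{-1/3}$, then w.h.p.\ $\kout$ has a perfect matching.
\end{thm}

Write $k_r$ for the least $k$ that works in Conjecture~\ref{Conj}, and $\kappa_r=e^{r-1}/r$. Then $k_r=\kappa_r+O(1)$, and for all large $r$,
\[
k_r\in\{\lceil \kappa_r\rceil,\ \lceil \kappa_r\rceil+1\},
\]
with the first value correct unless $\lceil\kappa_r\rceil-\kappa_r<\kappa_r^{-1/3}$. We do not know whether $k_r=\lceil\kappa_r\rceil$ for \emph{every} $r$. Our $k_0$ is very large, and in particular we do not decide whether $k=3$ suffices for $r=3$.

Like those of \cite{JKV,AsSh}, our proof establishes a counting statement. We write $\Phi$ for the number of p.m.s.

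\begin{thm}\label{ThmA'}
Under the hypotheses of Theorem~\ref{ThmA}{\rm (b)}, w.h.p.
\[
\Big|\frac rn\log\Phi(\kout)-\log\frac{rk}{e^{r-1}}\Big|\leq 3(rk)^{-7/5}.
\]
\end{thm}

Returning to the original problem, we deduce the following.

\begin{thm}\label{ThmB}
For each $r\geq 3$ there is a $c>0$ such that w.h.p.\ there are edge-disjoint perfect matchings $M_1,\ldots,M_{\lfloor c\log n\rfloor}$ with $M_j\subseteq\h_{T_j}$ for every $j$.
\end{thm}

\noindent
The case $j=1$ is Theorem~\ref{Kahn}, which contains the asymptotic threshold of \cite{AsSh}. We use none of the theorems of \cite{JKV,AsSh,HT}. We do use ideas from those papers, and these are identified in Section~\ref{Skeleton}.

\mn\textbf{Usage}

We set $m=n/r$ and treat the two hosts together. We write $\K_v$ for the set of edges of $\K$ containing $v$, and $q=1/|\K_v|$. A set of vertices is \emph{balanced} if it can be partitioned into edges of $\K$. This means that its size is divisible by $r$ or, in the partite case, that it meets all parts equally.

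Logarithms are natural. We use $H(\cdot)$ for entropy, and $H(\alpha)$ for the binary entropy function when $\alpha$ is a number. Asymptotic notation refers to $n\to\infty$, with implied constants depending on $r$ and $k$, and $n$ is always assumed large.

\section{Skeleton}\label{Skeleton}

In this section we reduce Theorems~\ref{ThmA} and \ref{ThmA'} to two lemmas.

It is convenient to make all choices independent. A \emph{slot} is a pair $\gs=(v,i)\in V\times[k]$, and is \emph{owned} by $v$. Let $\h=(A_\gs)$, where the edges $A_\gs$ are independent and $A_{(v,i)}$ is uniform from $\K_v$. With probability $1-O(1/n)$ the $A_\gs$'s are distinct, and we may couple $\h$ with $\kout$ so that they then have the same edges. So we work with $\h$.

Until Section~\ref{Reduction}, a \emph{matching} is a set $M$ of slots whose edges are disjoint. We write $V(M)$ for the union of these edges and say $M$ \emph{avoids} $X$ if $V(M)\cap X=\emptyset$. The vertices outside $V(M)$ are the \emph{holes} of $M$, and $h(M)$ is their number. Thus $\Phi=\Phi(\h)$ counts matchings without holes. Set
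\[
D=rk,\qquad \beta=\log D-(r-1),\qquad \eta=D^{-7/5}.
\]
There are $Dm$ slots, and $D$ is the average degree. We will see in Section~\ref{Moments} that, for any $k$,
\begin{equation}\label{EPhi}
\E\Phi=e^{\beta m+O(\log n)}.
\end{equation}
With Markov's Inequality this gives Theorem~\ref{ThmA}(a) and the upper bound in Theorem~\ref{ThmA'}.

From now on we assume the hypotheses of Theorem~\ref{ThmA}(b). They give
\begin{equation}\label{hyp}
\beta\geq 1-e^{-\beta}\geq k^{-4/3}\geq D^{-4/3}\qquad\text{and}\qquad r\leq 1+\log D.
\end{equation}
We will freely use inequalities that hold for large $D$. By \eqref{hyp}, any fixed power of $r$ is negligible compared with any fixed positive power of $D$, so an absolute $k_0$ supports all of them. It remains to show
\begin{equation}\label{Main}
\pr\big(\Phi<e^{(\beta-3\eta)m}\big)=O(n^{-2r}).
\end{equation}

We allow holes, at a price. For $L>0$ and $\gl=e^{-L}$, let
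\[
Z=\sum_M\gl^{h(M)},\qquad \mu(M)=\gl^{h(M)}/Z,\qquad F(L)=\E\log Z,
\]
where $M$ runs over matchings of $\h$. More generally, for $X\subseteq V$ let
\[
Z(X)=\sum\{\gl^{h(M)-|X|}:M\text{ avoids }X\},
\]
so that $\mu(M\text{ avoids }X)=\gl^{|X|}Z(X)/Z$. Note that
\begin{equation}\label{fresh}
\text{$Z(X)$ does not depend on the slots owned by vertices of $X$.}
\end{equation}
We will let $L$ increase from $L_0$ to $L_1$, where
\[
L_0=D^{1/20},\qquad L_1=(3r\log n)^3,\qquad\text{and we write } s=L^{1/3}.
\]

The bounded differences inequality \cite{McD} says that a function of $N$ independent variables, each of which can change it by at most $b$, falls $a$ below its mean with probability at most $\exp[-2a^2/(Nb^2)]$. Deleting a slot divides $Z$ by a factor between $1$ and $1+\gl^{-r}$. So for $L\leq L_1$,
\begin{equation}\label{conc}
\pr\big(\log Z<F(L)-n^{4/5}\big)\leq e^{-\sqrt n}.
\end{equation}

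The two lemmas are as follows.

\begin{lemma}\label{Start}
$F(L_0)\geq(\beta-\eta)m$.
\end{lemma}

\begin{lemma}\label{Fill}
If $L\in[L_0,L_1]$ and $F(L)\geq(\beta-2\eta)m$, then for each $U\in\K$,
\[
\pr\big(Z(U)>e^LZ\big)\leq 2e^{-s}.
\]
\end{lemma}

\begin{proof}[Proof of \eqref{Main}]
Write $\langle\cdot\rangle$ for expectation under $\mu$, and suppose $L$ is as in Lemma~\ref{Fill}. For each $U\in\K$,
\[
\E\,\mu(M\text{ avoids }U)\leq 2e^{-s}+e^{-(r-1)L}\leq 3e^{-s}.
\]
The holes of $M$ form a balanced set, so they contain at least $(h(M)/r)^r$ members of $\K$. Since $|\K|\leq(em)^r$, it follows that
\begin{equation}\label{holes}
\E\langle (h/r)^r\rangle\leq 3(em)^re^{-s}.
\end{equation}
By Jensen's Inequality, $-F'(L)=\E\langle h\rangle\leq 4ne^{-s/r}$. But
\[
\int_{L_0}^\infty 4n\exp[-L^{1/3}/r]\,dL<\eta m,
\]
because $L_0^{1/3}/r\geq D^{1/70}$. So by Lemma~\ref{Start} and continuity, $F$ cannot descend to $(\beta-2\eta)m$ anywhere in $[L_0,L_1]$.

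In particular \eqref{holes} holds at $L=L_1$, where it gives $\E\,\mu(h>0)=O(n^{-2r})$. Thus with probability $1-O(n^{-2r})$ we have $\Phi=\mu(h=0)Z\geq Z/2$. Together with \eqref{conc}, this gives \eqref{Main}.
\end{proof}

\mn\emph{Orientation.}
The main point is Lemma~\ref{Fill}, which says that $r$ given holes can be filled without losing too much weight. Two ideas behind it come from \cite{JKV,AsSh}. The first is that the edges of $\h$ are a random sample from $\K$, so that if most of them carry their share of the matchings, then $Z(X\cup U)/Z(X)$ is not too small for most $U\in\K$. Our Lemma~\ref{Poor} is a crude sequential form of the resampling argument of \cite[Section 9]{AsSh}. The second is to combine this with the independence in \eqref{fresh} to cover a hole by one of its own edges.

When degrees are logarithmic, the second step succeeds at every vertex. When they are bounded it fails with constant probability, and this is the difficulty. We answer a failure by covering the holes anyway, which creates a bounded number of new holes, and we then try to fill those. This process is subcritical, as we show by counting its possible histories, somewhat in the manner of \cite{MT}. Letting $L$ vary means that we need only treat a fixed $U$, with a failure probability that improves as $L$ grows.

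\mn\emph{Outline.}
Section~\ref{Moments} has the first and second moment estimates, and Section~\ref{Ent} proves Lemma~\ref{Start}. Section~\ref{Props} shows that typical sets of vertices are cheap to remove, and Section~\ref{PFill} uses this to prove Lemma~\ref{Fill}. Theorem~\ref{ThmB} is derived in Section~\ref{Reduction}, with some routine estimates left to an appendix.

\section{Moments}\label{Moments}

Let $P_i$ be the number of partitions of a balanced $ri$-set into edges of $\K$. It is $(ri)!/(r!^i\,i!)$ or $(i!)^{r-1}$, according to the host. In both cases Stirling's Formula gives, uniformly for $0\leq i\leq m$,
\begin{equation}\label{psi}
P_i(Dq)^i=e^{\psi(i)+O(\log n)},\qquad\text{where }\psi(i)=i\,[\beta+(r-1)\log(i/m)].
\end{equation}
An edge of $\K$ can occupy any of $D$ slots, and occupies a given one with probability $q$. So $\E\Phi=P_m(Dq)^m$, which is \eqref{EPhi}. Since $\psi(i)\leq\beta m$ for all $i$, we also have
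\begin{equation}\label{first}
\E\,|\{M:h(M)=ra\}|\leq\binom n{ra}e^{\beta m+O(\log n)}.
\end{equation}

For $\alpha\in[0,1]$ define
\[
g(\alpha)=H(\alpha)-\alpha\beta+(1-\alpha)\big[(r-1)\log(1-\alpha)+\log(1-1/D)\big].
\]

\begin{lemma}\label{Pairs}
The expected number of pairs of matchings $(M,M')$ with $h(M)=ra$, $h(M')=rb$ and $|M\cap M'|=j$ is at most
\[
\binom n{ra}\binom n{rb}^2\,2^{a+rb}\exp\big[(2\beta+g(j/m))m+O(\log n)\big].
\]
\end{lemma}

\begin{proof}
Fix the slots of $M$ and condition on their edges. There are at most $\binom mj\binom n{rb}$ choices for $M\cap M'$ and the holes of $M'$. The set $R$ of remaining vertices has size $ri$, where $i=m-j-b$, and has at most $P_i$ partitions into edges.

Each edge $A$ of such a partition must occupy a slot not in $M$. There are $D-w(A)$ choices for this slot, where $w(A)$ is the number of vertices of $A$ that own slots of $M$. The slots of $M\sm M'$ have $m-a-j$ distinct owners, and all but at most $rb$ of them lie in $R$. Hence
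\[
\prod_A(D-w(A))\leq D^i(1-1/D)^{\sum w(A)}\leq D^i(1-1/D)^{m-j}\,2^{a+rb}.
\]
So by \eqref{psi} the conditional expected number of $M'$ is at most
\[
\binom mj\binom n{rb}2^{a+rb}(1-1/D)^{m-j}e^{\psi(i)+O(\log n)}.
\]
Since $\psi(x)/x$ is increasing, $\psi(i)\leq\psi(m-j)-\psi(b)$. Since $\beta\geq0$, we have $e^{-\psi(b)}\leq(m/b)^{rb}\leq\binom n{rb}$. Finally,
\[
\binom mj(1-1/D)^{m-j}e^{\psi(m-j)}\leq e^{(\beta+g(j/m))m}.
\]
Multiplying by \eqref{first} gives the lemma.
\end{proof}

Set $\delta=900D^{-2}\log D$ and $\gamma=D^{-1/10}$.

\begin{lemma}\label{gLemma}
We have $g(\alpha)\leq\delta$ for all $\alpha$, and $g(\alpha)\leq-10\eta$ for $\alpha\geq(1+\gamma)/D$.
\end{lemma}

\begin{proof}
If $\alpha\geq1/2$ then $H(\alpha)\leq-2(1-\alpha)\log(1-\alpha)$. As $r\geq3$, this gives $g(\alpha)\leq-\beta/2$, which is less than $-10\eta$ by \eqref{hyp}.

For $\alpha\leq1/2$ put $u=\alpha D$ and write
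\[
g(\alpha)=-\alpha\log u-(1-\alpha)\log\frac{1-\alpha}{1-1/D}+(r-1)\big[\alpha+(1-\alpha)\log(1-\alpha)\big].
\]
The middle term is at most $\alpha-1/D$, the expression in square brackets is at most $\alpha^2$, and $r-1\leq\log D$. So
\begin{equation}\label{Dg}
Dg(\alpha)\leq-(u\log u-u+1)+u^2(\log D)/D.
\end{equation}
For $30\leq u\leq D/2$ we have $u(\log D)/D\leq\log u-2$, since by concavity it is enough to check the endpoints. Then \eqref{Dg} gives $g(\alpha)\leq-30/D$.

For $u\leq30$ the last term of \eqref{Dg} is at most $D\delta$. Also $u\log u-u+1$ is nonnegative, and is at least $\gamma^2/3$ when $u\geq1+\gamma$. Since $\gamma^2/(3D)-\delta>10\eta$, both assertions follow.
\end{proof}

\section{Entropy}\label{Ent}

Here we prove Lemma~\ref{Start}. We compare $\h$ with a \emph{planted} model, a familiar device (see e.g.\ \cite{AC}). The comparison uses a coupling due to Marton \cite{Marton}, whose short proof we include.

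Let $\g=(B_\gs)$ have the law of $\h$ reweighted by $\Phi/\E\Phi$. Its relative entropy with respect to the law of $\h$ is $\Delta=\E\log(\Phi(\g)/\E\Phi)$, where $\E\Phi$ always refers to $\h$. By Jensen's Inequality and Lemmas~\ref{Pairs} and \ref{gLemma} (with $a=b=0$),
\begin{equation}\label{KL}
0\leq\Delta\leq\log\frac{\E\Phi^2}{(\E\Phi)^2}\leq2\delta m.
\end{equation}

Given $\g$, let $M,M'$ be independent uniform p.m.s of $\g$, and let $p_\gs=\pr(\gs\in M\mid\g)$. Let $W$ be the number of pairs of p.m.s of $\h$ that share at least $2m/D$ slots. The event $\{\Phi(\g)<e^{-\eta m}\E\Phi\}$ has probability at most $e^{-\eta m}$. Treating it separately, and using the same two lemmas, we find
\[
\pr(|M\cap M'|\geq2m/D)\leq e^{-\eta m}+e^{\eta m}\,\E W/(\E\Phi)^2=o(1).
\]
Therefore
\begin{equation}\label{overlap}
\E\sum_\gs p_\gs^2=\E|M\cap M'|\leq3m/D.
\end{equation}

We now construct $\h$ from $\g$. Order the slots. For $\gs=(v,i)$, let $f_\gs$ be the density, with respect to uniform measure on $\K_v$, of the conditional law of $B_\gs$ given the earlier $B$'s. Given $\g$, independently for each $\gs$ and independently of $M$, set $A_\gs=B_\gs$ with probability $\min\{1,1/f_\gs(B_\gs)\}$. Otherwise draw $A_\gs$ from the law proportional to $(1-f_\gs)_+$.

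Given the earlier $A$'s and $B$'s, the density of $A_\gs$ is $\min\{f_\gs,1\}+(1-f_\gs)_+=1$. So $\h=(A_\gs)$ has the correct law. Moreover
\[
c_\gs:=\pr(A_\gs\neq B_\gs\mid\g)=(1-1/f_\gs(B_\gs))_+.
\]
For all $x\geq0$ we have $x(1-1/x)_+^2\leq2(x\log x-x+1)$. So the chain rule for relative entropy gives $\E\sum c_\gs^2\leq2\Delta$.

Let $J=\{\gs\in M:A_\gs\neq B_\gs\}$. By Cauchy--Schwarz, \eqref{KL} and \eqref{overlap},
\[
\E|J|=\E\sum_\gs p_\gs c_\gs\leq m\sqrt{12\delta/D}\leq\rho m,\qquad\text{where }\rho=D^{-3/2}\log D.
\]
Subadditivity and concavity of entropy then give
\[
H(J)\leq Dm\,H(\rho/D)\leq\rho m\log(eD/\rho).
\]
Now $N=M\sm J$ is a matching of $\h$ with $r|J|$ holes, and
\[
H(N\mid\h)\geq H(N\mid\h,\g)\geq H(M\mid\h,\g)-H(J).
\]
Here $H(M\mid\h,\g)=\E\log\Phi(\g)$, which is at least $\log\E\Phi$ by \eqref{KL}.

For a fixed $\h$ and any random matching $N$ of $\h$, Jensen's Inequality gives $\log Z\geq H(N)-L\,\E h(N)$. Applying this conditionally on $\h$ and averaging, we get
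\[
F(L_0)\geq\beta m-O(\log n)-\rho m\,[\,rL_0+\log(eD/\rho)\,].
\]
This is at least $(\beta-\eta)m$, since $\rho L_0=D^{-29/20}\log D$.\qed

\section{Properties $\mE$ and $\mF$}\label{Props}

In this section and the next, $L$ satisfies the hypotheses of Lemma~\ref{Fill}. Thus $D^{1/60}\leq s\leq3r\log n$. We set
\[
\tau=\lceil s^{3/2}\rceil\qquad\text{and}\qquad\theta=1/(10r).
\]

Say $\h$ has property $\mE$ if, for every set $\f$ of matchings with $\mu(\f)\geq e^{-\sqrt n}$, all but a $(16\gamma)$-fraction of the slots $\gs$ satisfy
\begin{equation}\label{typical}
\frac1{2D}\leq\mu(\gs\in M\mid\f)\leq\frac2D.
\end{equation}

\begin{lemma}\label{LemmaE}
With probability at least $1-2e^{-\sqrt n}$, $\h$ has property $\mE$.
\end{lemma}

\begin{proof}
Let
\begin{align*}
W_1&=\sum\{\gl^{h(M)}:h(M)\geq\gamma m\},\\
W_2&=\sum\{\gl^{h(M)+h(M')}:|M\cap M'|\geq(1+\gamma)m/D\}.
\end{align*}
Recall that $\gl\leq\exp[-D^{1/20}]$. By \eqref{first} and Lemmas~\ref{Pairs} and \ref{gLemma},
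\begin{align*}
\E W_1&\leq e^{\beta m+O(\log n)}\gl^{\gamma m/2}(1+\sqrt\gl)^n\leq e^{(\beta-9\eta)m},\\
\E W_2&\leq e^{(2\beta-10\eta)m+O(\log n)}(1+2\gl)^n(1+\sqrt{2\gl})^{2n}\leq e^{(2\beta-9\eta)m}.
\end{align*}
By Markov's Inequality and \eqref{conc}, with probability at least $1-2e^{-\sqrt n}$ we have
\[
W_1\leq e^{(\beta-8\eta)m},\qquad W_2\leq e^{(2\beta-8\eta)m},\qquad Z\geq e^{(\beta-3\eta)m}.
\]
Then $W_1/Z$ and $W_2/Z^2$ are at most $e^{-2\eta m}$. These are probabilities under $\mu$ and $\mu\times\mu$, and they remain exponentially small when $\mu$ is conditioned on an $\f$ as in $\mE$.

So the numbers $p_\gs=\mu(\gs\in M\mid\f)$ satisfy $\sum p_\gs\geq(1-\gamma)m$ and $\sum p_\gs^2\leq(1+2\gamma)m/D$. Hence
\[
\sum_\gs(p_\gs-1/D)^2\leq4\gamma m/D,
\]
and at most $16\gamma Dm$ slots have $|p_\gs-1/D|>1/(2D)$.
\end{proof}

We next pass from edges of $\h$ to arbitrary edges of $\K$. Call $U\in\K$ \emph{light for $X$} if $U\cap X\neq\emptyset$ or $Z(X\cup U)<e^{-\tau}Z(X)$. Call $X$ \emph{poor} if more than a $\theta$-fraction of $\K$ is light for $X$.

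\begin{lemma}\label{Poor}
A fixed $X$ of size at most $\log^3n$ is poor with probability at most $2e^{-5s}$.
\end{lemma}

\begin{proof}
Let $\gs_1,\ldots,\gs_\tau$ be uniform slots, independent of each other and of $\h$, and let $v_i$ be the owner of $\gs_i$. Define $Z_i(\cdot)$ like $Z(\cdot)$, but summing only over matchings that use none of $\gs_1,\ldots,\gs_i$. Call $U\in\K$ \emph{$i$-heavy} if
\[
U\cap X=\emptyset\qquad\text{and}\qquad Z_i(X\cup U)\geq Z_i(X)/(2D).
\]
Let $\theta_i(v)$ be the fraction of $\K_v$ that is not $i$-heavy. Set
\[
\xi=\prod_{i=1}^\tau(1+\theta_i(v_i))
\]
if the $\gs_i$'s are distinct and each $A_{\gs_i}$ is $i$-heavy, and $\xi=0$ otherwise. We estimate $\E\xi$ in two ways.

First fix distinct $\gs_i$'s. Reveal the edges in all other slots, and then $A_{\gs_\tau},\ldots,A_{\gs_1}$ in that order. When we come to $A_{\gs_i}$ we already know $Z_i(\cdot)$, so $A_{\gs_i}$ is $i$-heavy with conditional probability $1-\theta_i(v_i)$. Since $(1-x)(1+x)\leq1$, it follows that
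\begin{equation}\label{xi1}
\E\xi\leq1.
\end{equation}

Now fix instead an $\h$ that satisfies $\mE$ and for which $X$ is poor. Let $\theta^*(v)$ be the fraction of $\K_v$ that is light for $X$. Its average over $v$ exceeds $\theta$. Let $\f_i$ be the set of matchings that avoid $X$ and use none of $\gs_1,\ldots,\gs_i$. Call $\gs_i$ \emph{typical} if it satisfies \eqref{typical} with $\f=\f_{i-1}$.

Deleting from a matching the edges that meet $X$ is an at most $(kn+1)^{|X|}$-to-one map, and multiplies weights by at least $\gl^{r|X|}$. So
\[
\mu(\f_0)\geq\big(\gl^r/(kn+1)\big)^{|X|}=\exp[-\log^{O(1)}n].
\]

Suppose $\gs_1,\ldots,\gs_i$ are typical. Then they are distinct, their edges miss $X$, and $\mu(\f_i)\geq2^{-\tau}\mu(\f_0)$. This has two consequences. First, $\mu(\f_i)\geq e^{-\sqrt n}$, so $\mE$ applies to $\f_i$. Second,
\[
Z_i(X)\geq2^{-\tau}Z(X)\geq2De^{-\tau}Z(X).
\]
Since $Z_i(X\cup U)\leq Z(X\cup U)$, no light $U$ is $i$-heavy; thus $\theta_i(v)\geq\theta^*(v)$ for all $v$. On the other hand $A_{\gs_i}$ is $i$-heavy, since
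\[
Z_i(X\cup A_{\gs_i})=\mu(\gs_i\in M\mid\f_{i-1})\,Z_{i-1}(X)\geq Z_i(X)/(2D).
\]
We conclude that
\[
\xi\geq\prod_{i=1}^\tau\mathbf 1_{\{\gs_i\text{ typical}\}}(1+\theta^*(v_i)).
\]
Given any typical $\gs_1,\ldots,\gs_{i-1}$, property $\mE$ shows that the $i$th factor has mean at least $1+\theta-32\gamma\geq1+\theta/2$. So $\E[\xi\mid\h]\geq(1+\theta/2)^\tau$.

Comparing with \eqref{xi1}, the probability that $\mE$ holds and $X$ is poor is at most $(1+\theta/2)^{-\tau}\leq e^{-5s}$. Lemma~\ref{LemmaE} finishes the proof.
\end{proof}

Say $\h$ has property $\mF(X)$ if at least two thirds of the balanced $r(r-1)$-subsets $Y$ of $V\sm X$ satisfy
\begin{equation}\label{cheap}
Z(X\cup Y)\geq e^{-r\tau}Z(X).
\end{equation}
By \eqref{fresh}, this depends only on the slots owned by $V\sm X$.

\begin{lemma}\label{LemmaF}
For a fixed $X$ of size at most $\log^2n$, $\mF(X)$ fails with probability at most $e^{-4s}$.
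\end{lemma}

\begin{proof}
Let $U_1,\ldots,U_{r-1}$ be uniform members of $\K$, independent of each other and of $\h$, and let $X_i=X\cup U_1\cup\cdots\cup U_i$. By Lemma~\ref{Poor} and Markov's Inequality, with probability at least $1-20re^{-5s}\geq1-e^{-4s}$ the hypergraph $\h$ satisfies
\[
\pr(\text{one of }X_0,\ldots,X_{r-2}\text{ is poor}\mid\h)\leq1/10.
\]
For such an $\h$, with probability at least $9/10-r\theta=4/5$, no $U_i$ is light for $X_{i-1}$. In that case $X,U_1,\ldots,U_{r-1}$ are disjoint and $Y=\bigcup U_i$ satisfies \eqref{cheap}. Conditioning on disjointness can only increase the probability of this event, and it makes $Y$ uniform among the balanced $r(r-1)$-subsets of $V\sm X$.
\end{proof}

\section{Proof of Lemma~\ref{Fill}}\label{PFill}

Fix $U\in\K$, and set $t=\lceil s/\sqrt D\rceil$ and $\Gamma=D^{r^2}$. Since $s\geq D^{1/60}$,
\begin{equation}\label{params}
t\leq s,\qquad\Gamma^t\leq e^s,\qquad r\tau t\leq s^3=L.
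\end{equation}

\mn\emph{The procedure.}
We maintain a set $X$ of vertices, a matching $N$ with $V(N)\subseteq X$, and a set $C\subseteq X$. Initially $X=U$ and $N=C=\emptyset$. The vertices of $Q=X\sm V(N)$ are \emph{pending}. The set $C$ will consist of holes whose price has already been paid. Certain slots will be \emph{recorded} as we go.

If $Q$ contains no edge of $\K$, the procedure \emph{succeeds} and stops. Otherwise it begins a new round, up to a limit of $t$ rounds. All ties below are broken according to fixed orderings.

Choose $R\in\K$ with $R\subseteq Q$. Let $I$ be the set of $i\in[k]$ for which no slot of $R\times\{i\}$ has been recorded, and for $i\in I$ put
\[
Y_i=\bigcup_{x\in R}A_{(x,i)}\sm R.
\]
Call $i$ \emph{clear} if the edges $A_{(x,i)}$, $x\in R$, are disjoint and each meets $X$ only in its owner. In this case $Y_i$ is a balanced $r(r-1)$-subset of $V\sm X$. Call $i$ \emph{good} if it is clear and $Y_i$ satisfies \eqref{cheap}.

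If $\mF(X)$ fails, or no $i\in I$ is clear, we \emph{abort}. Otherwise the round is of one of two types.

\mn
(i) If there is a good $i$, choose one. Add $R\times\{i\}$ to $N$ and $Y_i$ to $X$, and record the slots of $R\times\{i\}$.

\mn
(ii) If there is no good $i$, choose a clear $i$ and write $Y=Y_i$. Let $\J(Y)$ be the set of matchings that avoid $X$ and all of whose edges meet $Y$, including the empty matching. Classifying the matchings that avoid $X$ by their edges meeting $Y$, we have
\begin{equation}\label{expand}
Z(X)=\sum_{J\in\J(Y)}\gl^{|Y\sm V(J)|}\,Z(X\cup Y\cup V(J)).
\end{equation}
If $|\J(Y)|>e^{r\tau}$, abort. Otherwise choose a $J$ giving a largest term of \eqref{expand}. Add $R\times\{i\}$ to $N$, $Y\cup V(J)$ to $X$, and $Y\sm V(J)$ to $C$. Record the slots of $R\times\{i\}$ and of $J$.

\medskip
In either case the vertices of $R$ cease to be pending, and never become pending again. In case (ii) the vertices of $V(J)\sm Y$, fewer than $r^3$ in number, become pending. Throughout, $|X|=O(\log n)$.

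Every recorded slot is owned by a vertex of the current $X$. A pending vertex owns at most one recorded slot, since such a slot must belong to the $J$ that brought the vertex into $X$. So $|I|\geq k-r$ in every round.

\mn\emph{Success is enough.}
Each round multiplies $\gl^{|C|}Z(X)$ by at least $e^{-r\tau}$. So by \eqref{params} we always have $\gl^{|C|}Z(X)\geq e^{-L}Z(U)$.

The sets $X\sm Q$ and $X\sm C$ are always balanced. We claim that on success $|Q|\leq|C|$. For the complete host this holds because $|Q|<r$ and $|Q|\equiv|C|\pmod r$. For the partite host, $|Q\cap V'|-|C\cap V'|$ is the same for all parts $V'$, and $Q$ misses some part.

Adding $N$ to each matching that avoids $X$ now gives
\[
Z\geq\gl^{|Q|}Z(X)\geq\gl^{|C|}Z(X)\geq e^{-L}Z(U).
\]
So it is enough to show that the procedure succeeds with probability at least $1-2e^{-s}$.

\mn\emph{Histories.}
A \emph{history of length $j$} is a possible record of $j$ completed rounds, listing for each round its type and its recorded slots together with their edges. A history $\pi$ determines $X,N,C,R$ and $I$ in each of its rounds, and at the start of the next round. Let $\mS_\pi$ be the event that the slots recorded in $\pi$ contain the listed edges. It has probability $q^w$, where $w$ is the number of these slots, and it is necessary for the procedure to follow $\pi$. We claim that
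\begin{equation}\label{hist}
\sum\{\pr(\mS_\pi):\pi\text{ a history of length }j\}\leq\Gamma^j.
\end{equation}

To see this, consider extending a history by one round. There are at most $2k$ choices for the type and for $i$. The choices for the edges in $R\times\{i\}$ have total probability at most $1$. For a vertex $y$ there are $D/q$ ways to choose an edge containing $y$ and a slot for it. Assigning each edge of $J$ to its first vertex in $Y$, we see that the sum of $q^{|J|}$ over possibilities for $J$ and its edges is at most $(1+D)^{r(r-1)}$. Since $2k(1+D)^{r(r-1)}\leq\Gamma$, we have \eqref{hist}. The same count shows that for fixed $X$ and $Y$,
\begin{equation}\label{EJ}
\E|\J(Y)|\leq(1+D)^{r(r-1)}.
\end{equation}

We will also use the following facts, for fixed $X$ and $R$. Each $i$ is clear with probability $1-O(|X|/n)\geq1-n^{-1/2}$. By symmetry, given that $i$ is clear, $Y_i$ is uniform among the balanced $r(r-1)$-subsets of $V\sm X$. So if we condition on any values of the slots owned by $V\sm X$ for which $\mF(X)$ holds, then
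\begin{equation}\label{half}
\text{the indices $i$ are good independently, each with probability at least $1/2$.}
\end{equation}

\mn\emph{Aborting.}
Suppose the procedure follows a history $\pi$ of length less than $t$ and then aborts. With $X,R,I$ as determined by $\pi$, one of the following events occurs.
\begin{itemize}
\item $\mF(X)$ fails. By Lemma~\ref{LemmaF} this has probability at most $e^{-4s}$.
\item No $i\in I$ is clear. This has probability at most $n^{-(k-r)/2}\leq e^{-4s}$, since $s\leq3r\log n$.
\item Some clear $i\in I$ has $|\J(Y_i)|>e^{r\tau}$. For a given $Y$, the set $\J(Y)$ depends only on slots owned by $V\sm X$. So by \eqref{EJ} this has probability at most $\Gamma e^{-r\tau}\leq e^{-4s}$.
\end{itemize}
These events depend only on $R\times I$ and the slots owned by $V\sm X$. None of these slots is recorded in $\pi$, so the events are independent of $\mS_\pi$. By \eqref{hist} and \eqref{params}, the probability of aborting is at most $3t\,\Gamma^te^{-4s}\leq e^{-s}$.

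\mn\emph{Running out of time.}
Suppose the procedure follows a history $\pi$ of length $t$ and has still not succeeded. If $b$ of the rounds are of type (ii), then at the end
\[
r\leq|Q|\leq r-rt+br^3,
\]
so $b\geq t/r^2$.

For a round $j$ of type (ii), let $X_j,R_j,I_j$ be the sets at its start and $i_j$ the chosen index, all determined by $\pi$. Set $E_j=R_j\times(I_j\sm\{i_j\})$. Let $\mB_j$ be the event that $\mF(X_j)$ holds and no $i\in I_j\sm\{i_j\}$ is good (with respect to $X_j$ and $R_j$). If the procedure follows $\pi$, then $\mS_\pi$ and all the $\mB_j$'s hold.

No slot of $E_j$ is recorded in $\pi$, because slots recorded after round $j$ are owned by vertices of later $R$'s or by vertices outside $X_j$. Also, for $l>j$, the event $\mB_l$ depends only on $E_l$ and the slots owned by $V\sm X_l$. It therefore does not depend on $E_j$, since $R_j\subseteq X_l\sm R_l$.

Thus the slots outside $E_j$ determine $\mS_\pi$ and every $\mB_l$ with $l>j$. Given these slots, \eqref{half} bounds the probability of $\mB_j$ by $2^{-(k-r-1)}$. Applying this to the rounds of type (ii) in increasing order gives
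\[
\pr\Big(\mS_\pi\cap\bigcap_j\mB_j\Big)\leq2^{-(k-r-1)b}\,\pr(\mS_\pi).
\]
By \eqref{hist}, the probability of running out of time is at most
\[
\big[\Gamma\,2^{-(k-r-1)/r^2}\big]^t\leq e^{-t\sqrt D}\leq e^{-s}.
\]
This completes the proof of Lemma~\ref{Fill}, and so of Theorems~\ref{ThmA} and \ref{ThmA'}.\qed

\section{Reduction}\label{Reduction}

We now prove Theorem~\ref{ThmB}. As in \cite[Section 5]{DK} and \cite[Section 10]{AsSh}, we first cover the few exceptional vertices by hand. We then find $k$-out hypergraphs in what is left.

Let $\K=\binom Vr$ and fix $k$ as in Theorem~\ref{ThmA}(b). For each $A\in\K$ and $v\in A$, run an independent Poisson process of rate $q/r$. Each of its points is an \emph{arrival} of $A$, \emph{owned} by $v$. Listing the edges in order of first arrival gives the process of Section~\ref{Intro}, and we now measure the $T_j$'s on this clock. A given vertex lies in arrivals at rate $1$ and owns arrivals at rate $1/r$.

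With $c$ a small positive constant, set $\ell=\lfloor c\log n\rfloor$ and
\[
t^-=\big(1-\tfrac1{4r}\big)\log n,\qquad t^+=2\log n,\qquad\alpha=\tfrac1r\big(1-\tfrac1{2r}\big),\qquad K=k+8r.
\]
Note that $(r+1)\alpha>1$ and $2r\alpha\geq5/3$.

Let $\g$ be the set of edges that arrive by time $t^+$. Let $S$ be the set of vertices that own fewer than $K\ell$ arrivals at time $t^-$. Call a vertex \emph{low} if it lies in fewer than $2\ell$ arrivals at time $t^-$. For $x\in S$, call an edge $A\in\g$ containing $x$ \emph{shared} if there is a \emph{witness} $y\in S\sm\{x\}$, meaning that either $y\in A$, or $A$ meets an edge of $\g$ that contains $y$ but not $x$. The next lemma is proved in the appendix.

\begin{lemma}\label{Generic}
If $c$ is small enough, then w.h.p.

\noindent{\rm (a)} no edge arrives twice by time $t^+$, and $t^-<T_1\leq T_\ell<t^+$;

\noindent{\rm (b)} $|S|\leq n^{1-\alpha/2}$;

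\noindent{\rm (c)} each $x\in S$ lies in at most $4r$ shared edges, and in none if $x$ is low.
\end{lemma}

For $x\in S$ let $A_{x,j}$ be the $j$th unshared edge at $x$, in order of arrival. When the conclusions of the lemma hold, $A_{x,j}$ arrives by time $T_j$ for each $j\leq\ell$. Indeed, a low $x$ has no shared edges, and any other $x$ has at least $2\ell-4r\geq\ell$ unshared edges at time $t^-$. Unshared edges at different vertices of $S$ are disjoint. So the sets
\[
N_j=\{A_{x,j}:x\in S\}\qquad(j\leq\ell)
\]
are edge-disjoint matchings, each covering $S$. Let $X_j$ be the set of $r|S|$ vertices covered by $N_j$.

For each $v\notin S$, split the first $K\ell$ arrivals owned by $v$ into $\ell$ \emph{batches} of size $K$. We reveal the arrivals up to time $t^+$ in stages.

First reveal their times and owners. This determines $S$, and we may assume (b). The probability that $4r$ arrivals of a given batch meet $S$ is then $O(n^{-2r\alpha})$.

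Next reveal which arrivals meet $S$, and their edges. This determines the $N_j$'s, which we may assume exist. The other arrivals have independent edges, each uniform among the $r$-subsets of $V\sm S$ containing its owner. So for $v\notin X_j$, the probability that $4r$ of these other arrivals in the $j$th batch of $v$ meet $X_j$ is again $O(n^{-2r\alpha})$. Since $2r\alpha\geq5/3$, w.h.p.\ for every $j$ and every $v\notin X_j$, at least $k$ arrivals in the $j$th batch of $v$ miss $X_j$.

Finally reveal, for each $j$, which arrivals in the $j$th batches miss $X_j$, and keep the first $k$ of them for each $v\notin X_j$. These form a copy of the $\h$ of Section~\ref{Skeleton} on the set $V\sm X_j$, whose size is divisible by $r$ and asymptotic to $n$. By \eqref{Main} and a union bound, w.h.p.\ each of these $\ell$ copies has a p.m., say $N_j'$.

Put $M_j=N_j\cup N_j'$. The edges of $N'_j$ arrive by time $t^-$, miss $S$, and come from the $j$th batches. So by (a), the $M_j$'s are edge-disjoint perfect matchings, and $M_j$ is present at time $T_j$.\qed

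\section{Appendix: generics}\label{App}

Here we prove Lemma~\ref{Generic}. A Poisson variable of mean $a$ is at most $y\leq a$ with probability at most $e^{-a}(ea/y)^y$. So for small $c$,
\begin{equation}\label{tails}
\pr(v\in S)\leq n^{-\alpha}\qquad\text{and}\qquad\pr(v\text{ is low})\leq n^{-r\alpha}.
\end{equation}
There is room in these bounds: they remain true if we disregard the arrivals of any $O(n^{r-2})$ specified edges. Markov's Inequality now gives (b).

The same Poisson bound shows that a given vertex lies in fewer than $\ell$ arrivals at time $t^+$ with probability at most $n^{-3/2}$. The expected number of edges that arrive twice by time $t^+$ is $O(n^rq^2\log^2n)=o(1)$. Together with the standard fact that $T_1\sim\log n$ w.h.p., these give (a).

For (c), note that for fixed $j$ the expected number of $j$-edge subhypergraphs of $\g$ spanning $u$ vertices is $O(n^{u-(r-1)j}\log^jn)$. A connected one has $u\leq(r-1)j+1$, and has $u\leq(r-1)j-1$ if its incidence graph contains two independent cycles. So w.h.p.\ no connected subhypergraph with at most six edges has two independent cycles.

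Three shared edges at $x$ with a common witness would produce such a subhypergraph. So we may assume that any $x$ lying in more than $4r$ shared edges has more than $2r$ witnesses. In that case some connected subhypergraph with at most $4r$ edges contains $2r$ vertices of $S$. Disregarding the arrivals of the edges of this subhypergraph makes the relevant events independent. So by \eqref{tails} the expected number of such configurations is $O(n^{1-2r\alpha}\log^{4r}n)=o(1)$.

Similarly, if a low $x$ lies in a shared edge, then a connected subhypergraph with at most two edges contains $x$ and another vertex $y\in S$. Here we disregard the edges of the subhypergraph and, for $y$, also the edges containing $x$. The expected number of these configurations is then $O(n^{1-(r+1)\alpha}\log^2n)=o(1)$.\qed

\end{document}
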